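\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{ques}{Question}
\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bH{{\mathbb H}}
\def\cT{{\mathcal T}}
\def\oT{\overline{\mathcal T}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\pd{\partial}
\def\ep{\varepsilon}
\def\lev{\operatorname{lev}}
\def\Rre{\operatorname{Re}}
\def\noi{\noindent}
\def\ms{\medskip}
\def\bs{\bigskip}

\begin{document}
\title{Teichm\"uller spaces as closed submanifolds of complex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
{\it We prove that every finite dimensional Teichm\"uller space admits a
proper holomorphic embedding into a complex unit ball, and carries
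non-constant inner functions.}
\end{abstract}

\maketitle

\begin{center}
{\bf \S1. Introduction}
\end{center}

\ms
\noi{\bf 1.1} Let $\cT_{g,n}$ be the Teichm\"uller space of Riemann surfaces
of genus $g$ with $n$ punctures, of complex dimension $d=3g-3+n\geqslant1$.
The Bers embedding realizes $\cT_{g,n}$ as a bounded pseudoconvex domain in
$\bC^d$. Denote by $B^N_{\bC}$ the unit ball in $\bC^N$.

Every Stein manifold is a closed submanifold of some $\bC^N$. The bounded
analogue is the classical problem of deciding which bounded pseudoconvex
domains are closed submanifolds of a ball, or at least of a bounded convex
domain. We consider this problem for Teichm\"uller space.

\begin{ques}
Suppose $d\geqslant2$. Is there a proper holomorphic map from $\cT_{g,n}$ to a
bounded symmetric domain? Is there one to a ball?
\end{ques}

Strictly pseudoconvex domains embed properly into balls, by Forstneri\v c [F]
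and L\o w [L1]. On the other hand, the bidisk has no proper holomorphic map to
any ball ([R], \S15.2), and Sibony [S] found a smooth bounded pseudoconvex
domain with no proper holomorphic map to any bounded convex domain. None of
these results decides Question 1. Gupta and Seshadri [GS] showed that no
bounded realization of $\cT_{g,0}$ has a locally strictly convex boundary
point. The Bers boundary contains copies of smaller Teichm\"uller spaces, and
analytic disks in the boundary are what rules out the bidisk. The period map
to the Siegel upper half space is not proper, and Antonakoudis [An] proved that
for $d\geqslant2$ no holomorphic map from $\cT_{g,n}$ to a bounded symmetric
domain is isometric for the Kobayashi metrics. As far as we know, Question 1
has not been answered for any Teichm\"uller space of dimension at least $2$.

\ms
\noi{\bf 1.2} We show that the answer is affirmative in all cases.

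\begin{theo}
For every $(g,n)$ with $3g-3+n\geqslant1$, there are an integer $N$ and a
proper holomorphic embedding $\cT_{g,n}\rightarrow B^N_{\bC}$.
\end{theo}

\begin{coro}
(a). $\cT_{g,n}$ is biholomorphic to a closed complex submanifold of a
polydisk, and to one of a Siegel upper half space.\\
(b). Let $X_k\rightarrow\cdots\rightarrow X_1\rightarrow X_0=\{\mbox{point}\}$
be a tower of holomorphic families of hyperbolic Riemann surfaces of finite
type. Then the universal covering of $X_k$ is biholomorphic to a closed complex
submanifold of a polydisk.
\end{coro}

\noi{\bf Remarks}\\
Part (b) applies to Kodaira fibrations. It also applies to the Zariski
neighborhoods of an arbitrary point of a projective manifold which Griffiths
[G] uniformized by bounded domains. The proof of Theorem 1 does not give an
explicit value of $N$.

\ms
The same construction gives the analogue of Aleksandrov's theorem [Al] on inner
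functions in the ball.

\begin{theo}
Let $3g-3+n\geqslant1$ and $x_0\in\cT_{g,n}$. There is a holomorphic function
$f$ on $\cT_{g,n}$ with $|f|<1$ which has a limit of modulus $1$ along almost
every Teichm\"uller ray from $x_0$, with respect to the Thurston measure.
\end{theo}

\bs
\begin{center}
{\bf \S2. Preliminaries and Kleinian groups}
\end{center}

\ms
\noi{\bf 2.1} We follow the scheme of Aleksandrov, Forstneri\v c and L\o w, in
which a bounded map is pushed towards the sphere by adding sums of peak
functions. The scheme needs peak functions which cover the boundary at
arbitrarily small scales with bounded overlap. Producing them is the main work.
We build them from multipliers of closed geodesics in hyperbolic $3$-manifolds,
and the bound on the overlap comes from the theory developed for the Ending
Lamination Theorem. The part of the boundary containing analytic disks is
treated separately in {\bf 4.2}.

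Both theorems are trivial for $d=1$, so we assume $d\geqslant2$. Let $S$ be the
underlying surface. The letter $C$ denotes positive constants depending only on
$S$ and on the choices fixed in {\bf 2.2} and {\bf 3.1}. A {\it curve} is an
essential non-peripheral simple closed curve up to isotopy. A {\it subsurface}
is connected and essential, and is neither an annulus nor a pair of pants. We
allow $S$ itself. For a subsurface $W$, denote by $\cC(W)$ its curve graph, by
$\pi_W$ the subsurface projection, and by $d_W$ the distance between
projections, cf.\ [MM]. The graphs $\cC(W)$ are uniformly Gromov hyperbolic,
and $d_W(\alpha,\beta)\leqslant C(1+i(\alpha,\beta))$ whenever it is defined.

\ms
\noi{\bf 2.2} Let $\cT\subset\bC^d$ be the Bers embedding based at a point
$x_0$, so that $x_0=0$. We recall some facts from [Be1] and [Ma]. Each
$x\in\oT$ determines a discrete faithful representation
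$\rho_x:\pi_1(S)\rightarrow PSL(2,\bC)$, parabolic at the punctures, and $x$ is
determined by the conjugacy class of $\rho_x$. The lower end of
$M_x=\bH^3/\rho_x(\pi_1(S))$ has a fixed conformal boundary $Y$. For $x\in\cT$
the group is quasi-Fuchsian. Let $\ell_x(\gamma)$ be the translation length of
$\rho_x(\gamma)$. Bers' inequality states that
$\ell_x(\gamma)\leqslant2\ell_Y(\gamma)$.

For a curve $\gamma$, the function $\operatorname{tr}^2\rho_x(\gamma)$ is
holomorphic on $\bC^d$ and omits $[0,4)$ on $\oT$. Hence the equation
$$\mu_\gamma+2+\mu_\gamma^{-1}=\operatorname{tr}^2\rho_x(\gamma),
\qquad|\mu_\gamma|\leqslant1,$$
defines an element $\mu_\gamma$ of the algebra $\cA$ of functions continuous on
$\oT$ and holomorphic on $\cT$. We have
$|\mu_\gamma(x)|=e^{-\ell_x(\gamma)}$, and $\mu_\gamma(x)=1$ exactly when
$\rho_x(\gamma)$ is parabolic. Let
$$E=\{x\in\pd\cT:\ \mu_\gamma(x)\neq1\ \mbox{for every curve}\ \gamma\}.$$
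For $x\in E$ there are no accidental parabolics, and the upper end of $M_x$ is
degenerate, with a minimal filling ending lamination $\lambda(x)$.

\begin{lemm}
Let $y_j\rightarrow y$ and $x_j\rightarrow x$ in $\oT$, with $y\in E$. Suppose
that $\gamma_j$ are curves with $\ell_Y(\gamma_j)\rightarrow\infty$, and that
$\ell_{y_j}(\gamma_j)$ and $\ell_{x_j}(\gamma_j)$ are bounded. Then $x=y$.
\end{lemm}

\noi{\bf Proof} Along a subsequence, $\gamma_j/\ell_Y(\gamma_j)$ converges to a
non-zero measured lamination $\nu$. Thurston's length function is jointly
continuous in the representation and the lamination, by Brock [Br]. So $\nu$
has length zero in both $M_y$ and $M_x$, which means that none of its
components is realizable in either manifold. Hence the support of $\nu$ is
$\lambda(y)$, and $\lambda(y)$ is an ending lamination of $M_x$. As it fills
$S$, the two manifolds have the same end invariants $(Y,\lambda(y))$. By the
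Ending Lamination Theorem [Mi2], [BCM], $\rho_x$ and $\rho_y$ are conjugate.
\qed

\ms
\noi{\bf 2.3} A pants decomposition is called {\it $L$-short at $x$} if
$\ell_x(\gamma)\leqslant L$ for each of its curves. Every complete hyperbolic
metric of finite area on $S$ has a {\it Bers decomposition}, that is, a pants
decomposition with curves of length at most a constant $L_B$. Fix a Bers
decomposition $P^-$ of $Y$. It is $2L_B$-short at every $x\in\oT$.

\begin{prop}
([BBCM], Theorem 1.2) For every $L$ there is $D$ with the following property.
Let $x\in\cT$ and let $P^+$ be a Bers decomposition of the upper conformal
boundary of $M_x$. If $P$ is $L$-short at $x$, then for every subsurface $W$
the set $\pi_W(P)$ lies within distance $D$ of a geodesic from $\pi_W(P^-)$ to
$\pi_W(P^+)$.
\end{prop}

\begin{prop}
([MM], [Mi2], [Bo]) Any two pants decompositions $P,P'$ are joined by a
hierarchy without annuli. This is a finite collection $H$ of tight geodesics
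$h$ in curve graphs $\cC(W_h)$, with the following properties.\\
(a). The subsurfaces $W_h$ are distinct. One of them is $S$. Each of the others
is a component of $W_f-v$ for some $f\in H$ and some simplex $v$ of $f$.\\
(b). The length of $h$ is at most $d_{W_h}(P,P')+C$.\\
(c). There is a sequence of elementary moves from $P$ to $P'$, each of which
runs along an edge of a geodesic $h\in H$ with $W_h$ of complexity one and is
supported in $W_h$. No edge is used twice.\\
(d). If $P$ and $P'$ are $L$-short at $x\in\cT\cup E$, then all terms of this
sequence are $L'$-short at $x$, where $L'$ depends only on $L$ and $S$.
\end{prop}

For (a), (b), (c) see [MM], \S\S4--6 and \S8, and also [Mi1], \S5. Part (d) is
the a priori bound of Minsky ([Mi2], \S7). In the form proved by Bowditch [Bo],
it says that if $\pd W$ and the two ends of a tight geodesic in $\cC(W)$ have
length at most $L$ in $M_x$, then all curves of the geodesic have length
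bounded in terms of $L$ and $S$. For $h\in H$, the ends of $h$ and the curves of
$\pd W_h$ belong to $P\cup P'$ or to geodesics with larger domains. So (d)
follows by applying this bound at most $d$ times.

We also use two facts on pleated surfaces, for $x\in\cT\cup E$. Recall that a
pleated surface is in particular a $1$-Lipschitz map $X\rightarrow M_x$
inducing $\rho_x$, where $X$ is a hyperbolic structure of finite area on $S$.
A Bers decomposition of $X$ is therefore $L_B$-short at $x$.

\ms
\noi{\it (i).} For every multicurve there is a pleated surface $X$ on which each
of its curves $\gamma$ has length $\ell_x(\gamma)$. By the collar lemma,
$\gamma$ meets a Bers decomposition of $X$ at most $C\ell_x(\gamma)$ times.

\ms
\noi{\it (ii).} If $P$ and $P'$ are $L$-short at $x$ and differ by an
elementary move, there is a pleated surface on which all curves of $P\cup P'$
have length at most $C(L+1)$. This is the halfway surface of [Mi1], \S4.

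\bs
\begin{center}
{\bf \S3. Pairs of pants and peak functions on the Bers compactification}
\end{center}

\ms
\noi{\bf 3.1} The aim of this section is Proposition 3 in {\bf 3.5}. We need to
sort curves into levels, independently of $x$, so that each $M_x$ has boundedly
many short curves at each level. Distance in $\cC(S)$ does not do this, because
a proper subsurface may contain arbitrarily many short curves. We therefore
keep only the pairs of pants which contain a fixed generic point of $S$. This
point plays the role of the puncture in the work of Futer and Schleimer [FS],
where the height of a cusp is compared with distance in the arc complex. The
principle that pairwise intersecting subsurfaces lead to a hyperbolic graph is
due to Masur and Schleimer [MS].

Realize curves as geodesics in the hyperbolic metric of $Y$. Realize
subsurfaces and pairs of pants as components of complements of geodesic
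multicurves. Fix a point $p$ lying on no simple closed geodesic. Let $\cW$ be
the set of subsurfaces containing $p$, and $\cP$ the set of pairs of pants
containing $p$. No two members of $\cW$ are disjoint, and a subsurface which
contains a member of $\cW$ belongs to $\cW$.

For a pants decomposition $P$, let $\Pi(P)\in\cP$ be the pair of pants of $P$
containing $p$. For $\Pi\in\cP$, let $\pd\Pi$ be its set of boundary curves and
put
$$\ell_x(\Pi)=\sum_{\gamma\in\pd\Pi}\ell_x(\gamma).$$
Note that $\pi_W(\pd\Pi)\neq\emptyset$ for every $W\in\cW$. Otherwise $W$ would
be disjoint from $\pd\Pi$, and would be contained in $\Pi$ since both contain
$p$.

\begin{lemm}
Suppose that $d_W(P,P')\leqslant r$ for all $W\in\cW$. Then along the sequence
of Proposition 2(c), the pair of pants containing $p$ changes at most
$C(r+1)^d$ times.
\end{lemm}

\noi{\bf Proof} A change can occur only at a move whose support contains $p$.
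So it suffices to count the edges of the geodesics $h\in H$ with $W_h\in\cW$.
By (b), each of these has length at most $r+C$. If $W_h\neq S$, then by (a) it
is a component of $W_f-v$ for some $f$, and $W_f\in\cW$ has larger complexity.
Each such $f$ accounts in this way for at most $C(r+1)$ geodesics $h$. The
complexity takes $d$ values, so there are at most $C(r+1)^{d-1}$ geodesics to
consider. \qed

\bs
\noi{\bf 3.2} There is a connected Gromov hyperbolic graph $\cG$, whose vertices
are the pants decompositions, with the following properties.

\ms
\noi(G1) Decompositions differing by an elementary move are adjacent. The maps
$\pi_W:\cG\rightarrow\cC(W)$, $W\in\cW$, are uniformly coarsely Lipschitz.

\noi(G2) For every $r$ there is $r'$ such that $d_{\cG}(P,P')\leqslant r'$
whenever $d_W(P,P')\leqslant r$ for all $W\in\cW$.

\noi(G3) Any two vertices are joined by a uniform quasi-geodesic whose image
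under each $\pi_W$, $W\in\cW$, is a uniform unparametrized quasi-geodesic.

\ms
This is a direct application of results of Behrstock, Hagen and Sisto. The
pants graph is a hierarchically hyperbolic space with respect to the
non-annular subsurface projections ([BHS1], Theorem G). The domains having no
component in $\cW$ form a set closed under nesting. By [BHS3], Proposition 2.4,
the corresponding factored space, which is the same set with a new metric, is
hierarchically hyperbolic with respect to the remaining domains. These all
contain $p$, so no two are orthogonal, and the factored space is Gromov
hyperbolic ([BHS4], \S2). Define $\cG$ by joining decompositions whose distance
in the factored space is at most a large constant. Disconnected domains have
uniformly bounded curve graphs and may be ignored. Then (G1) and (G2) come from
the projection and uniqueness axioms, and (G3) is the existence of hierarchy
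paths ([BHS2], Theorem 4.4).

For each $\Pi\in\cP$ choose a decomposition $P_\Pi$ with $\Pi(P_\Pi)=\Pi$, and
define the {\it level} of $\Pi$ by
$$\lev(\Pi)=d_{\cG}(P^-,P_\Pi).$$
If $\Pi(P)=\Pi$, then $P$ and $P_\Pi$ both contain $\pd\Pi$, so that
$d_W(P,P_\Pi)\leqslant C$ for all $W\in\cW$. By (G2),
\begin{equation}
|\lev(\Pi(P))-d_{\cG}(P^-,P)|\leqslant C.
\end{equation}
Hence there is $C_0$ such that $\lev(\Pi(P^-))\leqslant C_0$ and an elementary
move changes $\lev(\Pi(P))$ by at most $C_0$. Applying Lemma 2 to $P_\Pi$ and
$P_{\Pi'}$, we obtain
\begin{equation}
|\lev(\Pi)-\lev(\Pi')|\leqslant C\bigl(1+i(\pd\Pi,\pd\Pi')\bigr)^d
\qquad\mbox{for all}\ \Pi,\Pi'\in\cP.
\end{equation}

\bs
\noi{\bf 3.3} Next we locate pairs of pants in $M_x$. For each $\Pi\in\cP$ fix
a {\it standard pair} $a_\Pi,b_\Pi\in\pi_1(S)$, by which we mean a free basis
$a,b$ of $\pi_1(\Pi)$ such that $a$, $b$, $ab$ represent the three ends of
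$\Pi$. A point of $M_x$ is a {\it $k$-center} of $\Pi$ if it has a lift to
$\bH^3$ which both $\rho_x(a_\Pi)$ and $\rho_x(b_\Pi)$ move by at most $k$.

\begin{lemm}
Let $x\in\cT$ and $k\geqslant1$.\\
(a). Let $\Pi\neq\Pi'$ belong to $\cP$. If all curves of $\pd\Pi\cup\pd\Pi'$
have length at most $k$ on a pleated surface $X\rightarrow M_x$, then $\Pi$ and
$\Pi'$ have a common $Ck$-center.\\
(b). A given $\Pi'\in\cP$ has a common $k$-center with at most $e^{Ck}$ members
of $\cP$.
\end{lemm}

\noi{\bf Proof} (a). Two pairs of pants whose boundaries do not cross are equal
or disjoint. As $\Pi$ and $\Pi'$ both contain $p$, some $\beta\in\pd\Pi$ crosses
some $\beta'\in\pd\Pi'$. Now realize everything geodesically on $X$, and let
$z\in\beta\cap\beta'$.

Following $\beta'$ from $z$ into $\Pi$ gives an essential simple arc of length
at most $k$ in the metric completion of $\Pi$. If the arc ends on another
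boundary component, go along it, around that component, and back. If it ends on
the component where it started, close it up along that component. In either
case the resulting loop and $\beta$, suitably oriented, form a standard pair of
loops at $z$ of length at most $3k$. A pair of pants has only finitely many
standard pairs up to conjugacy. So a conjugate of $(a_\Pi,b_\Pi)$ is
represented by loops at $z$ of length at most $Ck$. The same holds for $\Pi'$,
and the image of $z$ in $M_x$ is the required center.

\ms
(b). Let $a=\rho_x(a_{\Pi'})$ and $b=\rho_x(b_{\Pi'})$. Let $U\subset\bH^3$ be
the convex set of points moved at most $k$ by both. We may assume
$U\neq\emptyset$.

We first claim that no non-trivial element of $\rho_x(\pi_1(S))$ moves a point
$z\in U$ by less than $e^{-Ck}$. Let $\ep_0$ be a Margulis constant. The
distance from the $\ep$-thin part to the $\ep_0$-thick part is at least
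$\frac12\log(\ep_0/\ep)-C$, see [BM] and [Mi2], \S3. If the claim failed, the
closed ball of radius $k$ about $z$ would lie in one component of the preimage
of the $\ep_0$-thin part. Then $a$ and $b$ would both preserve that component,
whose stabilizer is abelian. This is a contradiction.

Next we claim that $U$ has diameter at most $Ck$. Take two points of $U$ at
distance $2t$, and normalize them to be $(0,e^{\pm t})$ in the upper half space
$\bC\times\bR_+$. A matrix $(m_{ij})\in SL(2,\bC)$ moves $(0,e^{\pm t})$ by the
distance $r$ given by
$$2\cosh r=|m_{11}|^2+|m_{22}|^2+e^{\mp2t}|m_{12}|^2+e^{\pm2t}|m_{21}|^2.$$
Hence the diagonal entries of $a$ and $b$ have modulus at most $2e^{k/2}$, and
the other entries have modulus at most $2e^{k/2-t}$. It follows that the
commutator $[a,b]\neq1$ differs from the identity matrix by at most
$Ce^{2k-t}$. The first claim, applied at $(0,1)\in U$, gives $t\leqslant Ck$.

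Now fix $o\in U$. If $\Pi$ and $\Pi'$ have a common $k$-center, then a conjugate
of the pair $(a_\Pi,b_\Pi)$ moves a point of $U$ by at most $k$, and so moves
$o$ by at most $Ck$. The orbit of $o$ is $e^{-Ck}$-separated. Comparing
volumes, we see that at most $e^{Ck}$ pairs of group elements can occur. Such a
pair determines $\Pi$. \qed

\bs
\noi{\bf 3.4} The levels have the two properties that we need.

\begin{lemm}
There are constants $L_1$ and $C_1$ such that the following hold.\\
(a). For $x\in E$ and $R\geqslant C_0$, there is $\Pi\in\cP$ with
$R\leqslant\lev(\Pi)\leqslant R+C_0$ and $\ell_x(\Pi)<L_1$.\\
(b). For $x\in\cT$, $k\geqslant1$ and every $R$,
$$\#\{\Pi\in\cP:\ \lev(\Pi)=R,\ \ell_x(\Pi)\leqslant k\}\leqslant e^{C_1k}.$$
\end{lemm}

\noi{\bf Proof} (a). There are curves of bounded length in $M_x$ which converge
to $\lambda(x)$ in the Gromov boundary of $\cC(S)$, cf.\ [BBCM], \S2.2. By
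{\bf 2.3}(i), there are $L_B$-short decompositions $P$ with $d_S(P^-,P)$
arbitrarily large. By (G1) and (1) we may arrange that $\lev(\Pi(P))>R$. Join
$P^-$ to $P$ as in Proposition 2. All terms of the sequence are uniformly short
at $x$. The level is at most $C_0$ at the start and changes by at most $C_0$ at
each step, so it takes a value in $[R,R+C_0]$.

\ms
(b). Call $\Pi\in\cP$ {\it short} if $\Pi=\Pi(P)$ for some $P$ which is
$L_B$-short at $x$. We first show that each level contains at most $C$ short
pairs of pants.

Let $P$ be $L_B$-short and let $P^+$ be as in Proposition 1. Join $P^-$, $P$,
$P^+$ in pairs by paths as in (G3). Since $\cG$ is hyperbolic, some vertex
$P^*$ is within distance $C$ of all three paths. For $W\in\cW$, the set
$\pi_W(P^*)$ is then uniformly close to a geodesic from $\pi_W(P^-)$ to
$\pi_W(P)$, and to a geodesic from $\pi_W(P)$ to $\pi_W(P^+)$. By Proposition 1,
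the Gromov product of $\pi_W(P^-)$ and $\pi_W(P^+)$ at $\pi_W(P)$ is bounded.
Therefore $d_W(P^*,P)\leqslant C$, and (G2) gives $d_{\cG}(P^*,P)\leqslant C$.
We conclude that every $L_B$-short decomposition lies within distance $C$ of a
fixed geodesic of $\cG$ from $P^-$ to $P^+$.

Suppose that $P$ and $P'$ are $L_B$-short and that $\Pi(P)$ and $\Pi(P')$ have
the same level. By (1) and the last paragraph, $d_{\cG}(P,P')\leqslant C$. Hence
$d_W(P,P')\leqslant C$ for all $W\in\cW$. By Proposition 2(d) and Lemma 2, $P$
and $P'$ are joined by a sequence of uniformly short decompositions along which
the pair of pants containing $p$ changes at most $C$ times. At each change, the
old and the new pair of pants have a common $C$-center, by {\bf 2.3}(ii) and
Lemma 3(a). By Lemma 3(b), the old one leaves at most $C$ possibilities for the
new one. So once $P$ is fixed there are at most $C$ possibilities for
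$\Pi(P')$, as claimed.

Now let $\lev(\Pi)=R$ and $\ell_x(\Pi)\leqslant k$. Take a pleated surface $X$
for $\pd\Pi$ as in {\bf 2.3}(i), a Bers decomposition $P'$ of $X$, and put
$\Pi'=\Pi(P')$. Then $\Pi'$ is short and $i(\pd\Pi,\pd\Pi')\leqslant Ck$. By
(2), $|\lev(\Pi')-R|\leqslant Ck^d$, so there are at most $Ck^d$ possibilities
for $\Pi'$. By Lemma 3(a), either $\Pi=\Pi'$ or the two have a common
$Ck$-center. By Lemma 3(b), each $\Pi'$ leaves at most $e^{Ck}$ possibilities
for $\Pi$. \qed

\bs
\noi{\bf 3.5} We can now prove the result on which \S4 rests.

\begin{prop}
There are an integer $q$ and a number $c\in(0,1)$ with the following property.
Let $K\subset E$ and $Q\subset\cT$ be compact, let
$\varphi_1,\dots,\varphi_q:\oT\rightarrow\bC^l$ be continuous, and let $\eta>0$.
Then there are $w_1,\dots,w_q\in\cA$ and $H_1,\dots,H_q\in\cA^l$ such that\\
(a). $|w_m|\leqslant1$ on $\oT$ and $|w_m|\leqslant\eta$ on $Q$;\\
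(b). $\sum_{m=1}^q|w_m|^2\geqslant c$ on $K$;\\
(c). $|H_m-w_m\varphi_m|\leqslant\eta$ on $\oT$.
\end{prop}

\noi{\bf Proof} We may assume $K\neq\emptyset$. Fix an integer
$s\geqslant C_1+2$ and let
$$\cF_R=\{\Pi\in\cP:\ R\leqslant\lev(\Pi)\leqslant R+C_0\}.$$
By Lemma 4(b) there is $C_2\geqslant1$ such that
\begin{equation}
\sum_{\Pi\in\cF_R}e^{-(s-1)\ell_x(\Pi)}\leqslant C_2
\end{equation}
for all $R$ and all $x\in\cT$. Each term is continuous on $\oT$, so (3) holds
on $\oT$.

Let $R\geqslant C_0$. By Lemma 4(a) and compactness, there are finitely many
distinct $\Pi_j\in\cF_R$ such that the open sets $\{x:\ell_x(\Pi_j)<L_1\}$ cover
$K$ and each of them contains a point $y_j\in K$. Put
$$g_j=\frac1{C_2}\prod_{\gamma\in\pd\Pi_j}\mu_\gamma^s\in\cA,
\qquad c_0=\frac{e^{-sL_1}}{C_2}.$$
Then
\begin{equation}
\sum_j|g_j|\leqslant1\ \ \mbox{on}\ \oT,\qquad
\max_j|g_j|\geqslant c_0\ \ \mbox{on}\ K.
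\end{equation}
We claim that for any $\eta'>0$, if $R$ is large enough,
\begin{equation}
\sum_j|g_j(x)|\,|x-y_j|\leqslant\eta'\qquad\mbox{for all}\ x\in\oT.
\end{equation}
Choose $k\geqslant L_1$ with $e^{-k}\operatorname{diam}\cT\leqslant\eta'/2$. By
(3), the terms with $\ell_x(\Pi_j)>k$ contribute at most $\eta'/2$. For the
other terms, it suffices by (4) to show the following for large $R$: if
$\Pi\in\cF_R$, $y\in K$, $x\in\oT$ and
$\ell_y(\Pi),\ell_x(\Pi)\leqslant k$, then $|x-y|\leqslant\eta'/2$. Suppose this
fails along a sequence $R\rightarrow\infty$. Only finitely many pairs of pants
have boundary of bounded length on $Y$, so the longest curve of $\pd\Pi$ has
$Y$-length tending to infinity. Passing to convergent subsequences of the
points $x$ and $y$, we contradict Lemma 1. This proves (5).

The number of functions $g_j$ is not bounded. We reduce to a bounded number by
taking power sums, in the manner of Tur\'an. There are $q$ and $c\in(0,1)$,
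depending only on $c_0$, such that every finite sequence of complex numbers with
$\sum|z_j|\leqslant1$ and $\max|z_j|\geqslant c_0$ satisfies
\begin{equation}
\sum_{m=1}^q\Bigl|\sum_jz_j^m\Bigr|^2\geqslant c.
\end{equation}
Otherwise, for every $q\geqslant2$ there is such a sequence for which the left
side is less than $1/q$. Order each sequence by decreasing modulus, so that
$|z_j|\leqslant1/j$, and pass to a termwise limit. The limit satisfies
$\sum|z_j|\leqslant1$ and $z_1\neq0$. By dominated convergence, $\sum_jz_j^m=0$
for all $m\geqslant2$. The meromorphic function $\sum_jz_j^2/(1-tz_j)$ of
$t\in\bC$ then vanishes identically. But it has a pole at $1/z_1$. This proves
(6).

Finally define
$$w_m=\sum_jg_j^m,\qquad H_m=\sum_jg_j^m\,\varphi_m(y_j).$$
By (4) and (6) we have $|w_m|\leqslant1$ and (b). On $Q$, (5) gives
$|w_m|\leqslant\eta'/\operatorname{dist}(Q,\pd\cT)$. By uniform continuity there
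is $\Lambda$ such that
$|\varphi_m(x)-\varphi_m(y)|\leqslant\eta/2+\Lambda|x-y|$ on $\oT$. So (4) and
(5) give $|H_m-w_m\varphi_m|\leqslant\eta/2+\Lambda\eta'$. It remains to take
$\eta'$ small. \qed

\bs
\begin{center}
{\bf \S4. Proofs of the main results}
\end{center}

\ms
\noi{\bf 4.1} Let $l=q+d+1$ and $N=l+d+2$. Call a map $F:\oT\rightarrow\bC^N$
{\it admissible} if it has the form
$$F(x)=\bigl(f(x),G(x),\sigma(x),\sigma(x)x\bigr),\qquad
f,\sigma\in\cA,\ \ G\in\cA^l,$$
where $|F|<1$, $\Rre f>0$ and $\sigma\neq0$ everywhere on $\oT$. The last $d+1$
coordinates will make the limit map an embedding. Write $\delta(F)=1-|F|^2$.
We first push compact subsets of $E$ towards the sphere by changing $G$.

\begin{lemm}
Let $F$ be admissible, let $K\subset E$ and $Q\subset\cT$ be compact, and let
$\ep>0$. There is an admissible $F'$ such that $|F'-F|<\ep$ on $Q$,
$\delta(F')<\delta(F)+\ep$ on $\oT$, and $\delta(F')<\ep$ on $K$.
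\end{lemm}

\noi{\bf Proof} Let $\eta\in(0,1)$. Approximate $G$ on $\oT$ within $\eta$ by a
smooth map $G_1:\bC^d\rightarrow\bC^l$. Since $2d+1<2l$, a generic small
translation allows us to assume that $G_1$ avoids the real line spanned by the
first basis vector $e_1$. The unit sphere of $\bC^l$ with $e_1$ removed is
contractible, so the bundle of Hermitian orthogonal complements over it is
trivial. Pulling back a frame by $G_1/|G_1|$, we get continuous maps
$v_1,\dots,v_q:\oT\rightarrow\bC^l$ which are orthonormal at each point and
satisfy $|\langle v_m,G\rangle|\leqslant\eta$.

Apply Proposition 3 with $\varphi_m=\sqrt{\delta(F)/(2q)}\,v_m$. Let $F_1$ be
obtained from $F$ by replacing $G$ with $G+\sum_mH_m$. Then
$$\delta(F_1)=\delta(F)\Bigl(1-\frac1{2q}\sum_{m=1}^q|w_m|^2\Bigr)+O(\eta)
\qquad\mbox{on}\ \oT,$$
and $|F_1-F|=O(\eta)$ on $Q$, with constants depending only on $q$. The factor
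in parentheses lies in $[\frac12,1]$, and is at most $1-c/(2q)$ on $K$. As
$\delta(F)$ has a positive minimum on $\oT$, the map $F_1$ is admissible for
small $\eta$. Choose $j$ with $(1-c/(2q))^j<\ep/2$, and perform this step $j$
times, with $\eta$ small enough each time. \qed

\bs
\noi{\bf 4.2} The boundary points with accidental parabolics are all sent
towards the single point $e=(1,0,\dots,0)$ of the sphere. We use peak functions
with values close to a real interval, a device which goes back to Bishop. It is
important that the sets $O_\gamma$ below do not depend on $F$.

\begin{lemm}
Let $Q\subset\cT$ be compact and non-empty, and let $0<\ep<1$. There are open
subsets $O_\gamma\supset\{\mu_\gamma=1\}$ of $\oT$, one for each curve $\gamma$,
with the following property. For every admissible $F$ and every finite set
$\Gamma$ of curves, there is an admissible $F'$ such that $|F'-F|<\ep$ on $Q$,
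$\delta(F')<\delta(F)+\ep$ on $\oT$, and $\delta(F')<\ep$ on
$\bigcup_{\gamma\in\Gamma}O_\gamma$.
\end{lemm}

\noi{\bf Proof} Let $B^+$ be the compact set of
$\zeta=(f,Z)\in\bC\times\bC^{N-1}$ with $|\zeta|\leqslant1$ and
$\Rre f\geqslant0$. Consider the dilations of the ball towards $e$,
$$\Phi(\zeta,u)=\frac{\bigl((1+f)-u^2(1-f),\ 2uZ\bigr)}{(1+f)+u^2(1-f)}.$$
We have $\Phi(\zeta,1)=\zeta$ and $\Phi(\zeta,0)=e$. For $\zeta\in B^+$ and
$u\in[0,1]$, the denominator $J$ satisfies $|J|\geqslant1+u^2\geqslant2u$, and
direct computation gives
$$\delta(\Phi)=\frac{4u^2}{|J|^2}\,\delta(\zeta)\leqslant\delta(\zeta),\qquad
\Rre\langle\Phi,e\rangle=\frac{|1+f|^2-u^4|1-f|^2}{|J|^2}\geqslant0.$$
Let $\eta=\ep/10$ and $\Psi=(1-2\eta)\Phi+\eta e$. On $B^+\times[0,1]$ we have
$|\Psi|\leqslant1-\eta$, $\Rre\langle\Psi,e\rangle\geqslant\eta$ and
$|\Psi-\Phi|\leqslant3\eta$. By compactness there is $\theta\in(0,1)$ such that
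for all $\zeta\in B^+$ and all complex $u$ within distance $\theta$ of $[0,1]$,
we have $J\neq0$ and
\begin{equation}
|\Psi|<1,\qquad\Rre\langle\Psi,e\rangle>0,\qquad\delta(\Psi)<\delta(\zeta)+\ep,
\end{equation}
\begin{equation}
|\Psi-\zeta|<\ep\ \ \mbox{if}\ |u-1|\leqslant\theta,\qquad
\delta(\Psi)<\ep\ \ \mbox{if}\ |u|\leqslant\theta.
\end{equation}

Let $A=\theta^{-2/\theta}$. There are countably many curves, so we can choose
$c_\gamma>0$ with $\sum_\gamma c_\gamma/\min_Q|1-\mu_\gamma|\leqslant1$. Define
$$\tau_\gamma=\frac{c_\gamma}{4A},\qquad
O_\gamma=\{x\in\oT:\ |1-\mu_\gamma(x)|<\tau_\gamma\}.$$
Given $\Gamma$, let
$$h=\sum_{\gamma\in\Gamma}\frac{c_\gamma}{\tau_\gamma+1-\mu_\gamma},\qquad
u=(1+h)^{-\theta/2}.$$
Since $\Rre(1-\mu_\gamma)\geqslant0$, each term of $h$ belongs to $\cA$ and has
positive real part. So $u\in\cA$ vanishes nowhere, $|u|\leqslant1$ and
$|\arg u|\leqslant\theta$. In particular $u$ stays within distance $\theta$ of
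$[0,1]$. On $Q$ we have $|h|\leqslant1$, and hence $|u-1|\leqslant\theta$. On
$O_\gamma$ with $\gamma\in\Gamma$ we have
$\Rre h\geqslant c_\gamma/(4\tau_\gamma)=A$, and hence $|u|\leqslant\theta$.

Put $F'=\Psi(F,u)$. Its last $N-1$ coordinates are those of $F$ multiplied by a
common nowhere vanishing element of $\cA$. The lemma now follows from (7) and
(8). \qed

\bs
\noi{\bf 4.3} {\bf Proof of Theorem 1}

We first combine the two lemmas. Given an admissible $F$, a non-empty compact
set $Q\subset\cT$ and $0<\ep<1$, we claim that there is an admissible $F''$ with
\begin{equation}
|F''-F|<\ep\ \mbox{on}\ Q,\qquad
\delta(F'')<\delta(F)+\ep\ \mbox{on}\ \oT,\qquad
\delta(F'')<\ep\ \mbox{on}\ \pd\cT.
\end{equation}
Take the sets $O_\gamma$ of Lemma 6 for $Q$ and $\ep/2$. The set
$K=\pd\cT-\bigcup_\gamma O_\gamma$ is a compact subset of $E$. Apply Lemma 5 to
$F$, $K$, $Q$ and $\ep/2$, and call the result $F'$. The compact set
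$\{x\in\pd\cT:\delta(F')(x)\geqslant\ep/2\}$ misses $K$, so it is covered by
finitely many $O_\gamma$. Applying Lemma 6 to $F'$ and these curves gives
$F''$ satisfying (9).

Now let $F_0(x)=(\frac14,0,\sigma_0,\sigma_0x)$, where the constant $\sigma_0>0$
is so small that $|F_0|<\frac12$ on $\oT$. Let $Q_0=\{0\}$ and
$\ep_j=2^{-j-1}\sigma_0$. For $j\geqslant1$, obtain $F_j$ from $F_{j-1}$ by (9)
with $Q_{j-1}$ and $\ep_j$. Since $F_j$ is continuous on $\oT$, there is a
compact set $Q_j\subset\cT$ such that $\delta(F_j)<\ep_j$ on $\cT-Q_j$. We
enlarge $Q_j$ so that it contains $Q_{j-1}$ and all points of $\cT$ at distance
at least $1/j$ from $\pd\cT$.

The maps $F_j$ converge uniformly on compact subsets of $\cT$ to a holomorphic
map $F=(f,G,\sigma,\sigma x)$ with $|F|\leqslant1$ and
$|F(0)-F_0(0)|\leqslant\sigma_0/2$. Thus $|F(0)|<1$, and $|F|<1$ on $\cT$ by the
maximum principle. By the second inequality in (9),
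$$\delta(F)\leqslant\sum_{i\geqslant j}\ep_i=2\ep_j\qquad\mbox{on}\ \cT-Q_j.$$
Hence $F:\cT\rightarrow B^N_{\bC}$ is proper. Finally $\sigma(0)\neq0$, so
$\sigma$ vanishes nowhere by Hurwitz's theorem. The point $x$ is recovered
holomorphically from the last $d+1$ coordinates of $F(x)$. So $F$ is an
injective immersion, and therefore a proper embedding. \qed

\bs
\noi{\bf 4.4} {\bf Proof of Corollary 1}

The ball $B^N_{\bC}$ is a closed complex submanifold of a polydisk by [L2]. It
is also a closed totally geodesic complex submanifold of the Siegel upper half
space of genus $N+1$. This proves (a).

For (b), let $\widetilde X_j$ be the universal covering of $X_j$, and let the
fibers of $X_j\rightarrow X_{j-1}$ have type $(g,n)$. The family gives a
holomorphic classifying map $\widetilde X_{j-1}\rightarrow\cT_{g,n}$. By the
Bers isomorphism theorem [Be2], $\widetilde X_j$ is the fiber product of this
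map with the forgetful submersion $\cT_{g,n+1}\rightarrow\cT_{g,n}$. So it is a
closed submanifold of $\widetilde X_{j-1}\times\cT_{g,n+1}$. By induction
$\widetilde X_k$ is a closed submanifold of a product of Teichm\"uller spaces,
and (a) applies to each factor. \qed

\bs
\noi{\bf 4.5} {\bf Proof of Theorem 2}

Let $r_\lambda(t)$ be the Teichm\"uller ray from $x_0=0$ in the direction of a
projective measured lamination $\lambda$. Let $d\lambda$ be the Thurston
probability measure normalized at $x_0$. We use the following results of Miyachi
[My1], [My2]. For almost every $\lambda$, the ray $r_\lambda$ converges in $\oT$
to a point of $E$. The distribution $\omega$ of this point is the pluriharmonic
measure with pole at $0$, so that $\int h\,d\omega=h(0)$ for $h\in\cA$.
Moreover, every bounded holomorphic function on $\cT$ has a limit along almost
every $r_\lambda$.

Let $f\in\cA$ with $|f|<1$ on $\oT$, and let $Q\subset\cT$ be compact with
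$0\in Q$. Put $\psi=(1-|f|)/2$ and $I=\int\psi^2d\omega$. Choose a compact set
$K\subset E$ with $\int_K\psi^2d\omega\geqslant I/2$. Apply Proposition 3 with
$\varphi_m=(\psi,\psi\bar f)$ for all $m$, and write $H_m=(h_m,h_m')$. For some
$m$,
$$\int|h_m|^2d\omega\geqslant\frac{cI}{2q}-O(\eta),\qquad
\int h_m\bar f\,d\omega=h_m'(0)+O(\eta)=O(\eta).$$
For small $\eta$, the function $f'=f+h_m$ therefore satisfies $|f'|<1$ on $\oT$,
is as close to $f$ on $Q$ as we wish, and has
$$\int|f'|^2d\omega\geqslant\int|f|^2d\omega+\frac{cI}{4q}.$$
These integrals are at most $1$, so $I$ tends to $0$ when the step is repeated.
Hence $f$ can be approximated on $Q$ by functions $f''\in\cA$ with $|f''|<1$ on
$\oT$ and with $\int(1-|f''|)\,d\omega$ arbitrarily small.

Start with $f_0=0$ and $t_0=1$. For $j\geqslant1$, choose $f_j\in\cA$ with
$|f_j|<1$ and $\int(1-|f_j|)\,d\omega<2^{-j}$, such that
$|f_j-f_{j-1}|<2^{-j-1}$ on the closed Teichm\"uller ball of radius $t_{j-1}$
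about $0$. By dominated convergence, choose $t_j>t_{j-1}+1$ with
$$\int\bigl(1-|f_j(r_\lambda(t_j))|\bigr)\,d\lambda<2^{-j}.$$
The limit $f$ of the $f_j$ is holomorphic, with $|f|\leqslant1$ and
$|f(0)|\leqslant\frac12$. So $|f|<1$ on $\cT$. Furthermore
$\int(1-|f(r_\lambda(t_j))|)\,d\lambda<2^{1-j}$ for every $j$. Hence the limit
of $f$ along $r_\lambda$ has modulus $1$ for almost every $\lambda$. \qed

\bs
\noi{\bf References}

\ms
\noi[Al] Aleksandrov, A. B., The existence of inner functions in the ball.
Mat. Sb. 118 (1982), 147-163.

\ms
\noi[An] Antonakoudis, S. M., Teichm\"uller spaces and bounded symmetric domains
do not mix isometrically. Geom. Funct. Anal. 27 (2017), 453-465.

\ms
\noi[BHS1] Behrstock, J., Hagen, M., Sisto, A., Hierarchically hyperbolic spaces
I: curve complexes for cubical groups. Geom. Topol. 21 (2017), 1731-1804.

\ms
\noi[BHS2] Behrstock, J., Hagen, M., Sisto, A., Hierarchically hyperbolic spaces
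II: combination theorems and the distance formula. Pacific J. Math. 299 (2019),
257-338.

\ms
\noi[BHS3] Behrstock, J., Hagen, M., Sisto, A., Asymptotic dimension and
small-cancellation for hierarchically hyperbolic spaces and groups. Proc. Lond.
Math. Soc. 114 (2017), 890-926.

\ms
\noi[BHS4] Behrstock, J., Hagen, M., Sisto, A., Quasiflats in hierarchically
hyperbolic spaces. Duke Math. J. 170 (2021), 909-996.

\ms
\noi[Be1] Bers, L., On boundaries of Teichm\"uller spaces and on Kleinian groups
I. Ann. of Math. 91 (1970), 570-600.

\ms
\noi[Be2] Bers, L., Fiber spaces over Teichm\"uller spaces. Acta Math. 130
(1973), 89-126.

\ms
\noi[Bo] Bowditch, B. H., Length bounds on curves arising from tight geodesics.
Geom. Funct. Anal. 17 (2007), 1001-1042.

\ms
\noi[Br] Brock, J., Continuity of Thurston's length function. Geom. Funct. Anal.
10 (2000), 741-797.

\ms
\noi[BBCM] Brock, J., Bromberg, K., Canary, R., Minsky, Y., Convergence
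properties of end invariants. Geom. Topol. 17 (2013), 2877-2922.

\ms
\noi[BCM] Brock, J., Canary, R., Minsky, Y., The classification of Kleinian
surface groups II: the Ending Lamination Conjecture. Ann. of Math. 176 (2012),
1-149.

\ms
\noi[BM] Brooks, R., Matelski, J. P., Collars in Kleinian groups. Duke Math. J.
49 (1982), 163-182.

\ms
\noi[F] Forstneri\v c, F., Embedding strictly pseudoconvex domains into balls.
Trans. Amer. Math. Soc. 295 (1986), 347-368.

\ms
\noi[FS] Futer, D., Schleimer, S., Cusp geometry of fibered 3-manifolds. Amer.
J. Math. 136 (2014), 309-356.

\ms
\noi[G] Griffiths, P. A., Complex-analytic properties of certain Zariski open
sets on algebraic varieties. Ann. of Math. 94 (1971), 21-51.

\ms
\noi[GS] Gupta, S., Seshadri, H., On domains biholomorphic to Teichm\"uller
spaces. Int. Math. Res. Not. 2020, 2542-2560.

\ms
\noi[L1] L\o w, E., Embeddings and proper holomorphic maps of strictly
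pseudoconvex domains into polydiscs and balls. Math. Z. 190 (1985), 401-410.

\ms
\noi[L2] L\o w, E., The ball in $\bC^n$ is a closed complex submanifold of a
polydisc. Invent. Math. 83 (1986), 405-410.

\ms
\noi[Ma] Maskit, B., On boundaries of Teichm\"uller spaces and on Kleinian
groups II. Ann. of Math. 91 (1970), 607-639.

\ms
\noi[MM] Masur, H., Minsky, Y., Geometry of the complex of curves II:
hierarchical structure. Geom. Funct. Anal. 10 (2000), 902-974.

\ms
\noi[MS] Masur, H., Schleimer, S., The geometry of the disk complex. J. Amer.
Math. Soc. 26 (2013), 1-62.

\ms
\noi[Mi1] Minsky, Y., Bounded geometry for Kleinian groups. Invent. Math. 146
(2001), 143-192.

\ms
\noi[Mi2] Minsky, Y., The classification of Kleinian surface groups I: models
and bounds. Ann. of Math. 171 (2010), 1-107.

\ms
\noi[My1] Miyachi, H., Pluripotential theory on Teichm\"uller space II: Poisson
integral formula. Adv. Math. 432 (2023), 109265.

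\ms
\noi[My2] Miyachi, H., Bounded pluriharmonic functions and holomorphic functions
on Teichm\"uller space. Int. Math. Res. Not. 2024.

\ms
\noi[R] Rudin, W., Function Theory in the Unit Ball of $\bC^n$. Springer, 1980.

\ms
\noi[S] Sibony, N., Sur le plongement des domaines faiblement pseudoconvexes
dans des domaines convexes. Math. Ann. 273 (1986), 209-214.

\end{document}
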